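\documentclass[12pt,leqno]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{\it Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\LR}{\Lambda_{\mathbf{R}}}

\title{The Second Main Theorem for Holomorphic Curves in Fibred Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove the second main theorem conjectured by Griffiths and Vojta, with the sharp coefficient and truncation level one, for entire curves in any projective surface that maps onto an elliptic curve. We prove it also on an arbitrary projective surface, for entire curves along which some non-constant rational function has neither zeros nor poles. In both cases the divisor is any divisor with simple normal crossings. This covers all surfaces of irregularity one, and all entire curves in the plane that omit two algebraic curves. The main step is a rigidity theorem for stationary random sections of a fibration.
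\end{abstract}

\section{Introduction and results.}

Let $X$ be a smooth complex projective variety and let $f:\C\to X$ be a holomorphic curve. We call $f$ {\it non-degenerate} if its image is Zariski dense. We write $T_f(r,L)$ for its order function with respect to a divisor $L$, and $T_f(r)$ when $L$ is a fixed ample divisor. By $N_1(r,f^*D)$ we mean the counting function of the set $f^{-1}(D)$, every point being counted once. If $f$ is non-degenerate and $D$ has simple normal crossings, one expects that
\begin{equation}
\label{smt}
T_f(r,K_X+D)\leqq N_1(r,f^*D)+o(T_f(r))
\end{equation}
as $r\to\infty$ outside a set of finite measure. This is Griffiths' conjecture [G72], in the truncated form that corresponds to Vojta's general $abc$ conjecture [V98]. Its simplest consequence would be that no non-degenerate curve omits $D$ when $K_X+D$ is big.

Most of what is known for arbitrary $D$ comes from the quasi-Albanese map. By the logarithmic Bloch-Ochiai theorem [N81], a curve omitting $D$ is degenerate if the logarithmic irregularity $\bar q(X\setminus D)$ exceeds $\dim X$. From this Noguchi and Winkelmann [NW02] obtained the bound
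\begin{equation}
\label{nw}
l+q(X)\leqq\dim X+\mathrm{rank}_{\mathbf Z}\{c_1(D_i)\}_{i=1}^l
\end{equation}
for the components $D_1,\ldots,D_l$ omitted by a non-degenerate curve. Degeneracy was later proved for varieties of log general type with generically finite quasi-Albanese map ([NWY07], [CDY22]; cf.\ [DL07] for surfaces). The inequality (\ref{smt}) itself is known for curves in semi-abelian varieties [NWY08] and for varieties of maximal Albanese dimension [Y15]. For a fibration $\pi$ in curves, Yamanoi's theorem on small functions [Y04] gives (\ref{smt}) with an additional term $\epsilon T_f(r)+O(T_{\pi\circ f}(r))$, which in general is as large as the main term. For generic plane curves there are inequalities with truncation level one but without the sharp coefficient; see [HWX26] for two components.

Our purpose is to remove the additional term for surfaces.

\begin{theorem}
\label{main}
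Let $X$ be a smooth projective surface and let $f:\C\to X$ be non-degenerate. Assume one of the following:
\begin{enumerate}
\item $X$ has a non-constant morphism to an elliptic curve;
\item there is a non-constant rational function $\varphi$ on $X$ such that $\varphi\circ f$ has neither zeros nor poles.
\end{enumerate}
Then {\rm(\ref{smt})} holds for every divisor $D$ with simple normal crossings.
\end{theorem}

Nothing is assumed about the genus of the fibres, the Chern numbers of $X$, or the growth of $f$.

\begin{corollary}
\label{cor1}
The following hold as $r\to\infty$ outside a set of finite measure.
\begin{enumerate}
\item The inequality {\rm(\ref{smt})} is true on every surface with $q(X)=1$.
\item Let $f:\C\to\bP^2$ be non-degenerate and omit two distinct irreducible curves. Then every curve $D$ of degree $d$ with simple normal crossings satisfies
$$(d-3)T_f(r,\mathcal O(1))\leqq N_1(r,f^*D)+o(T_f(r)).$$
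\item Let $\phi$ be a non-constant entire function and let $h$ be meromorphic and transcendental over $\C(e^\phi)$. Let $a_j=R_j(e^\phi)$, $1\leqq j\leqq q$, where the graphs of the rational functions $R_j(t)$ and the lines $t=0,\infty$ form a divisor with simple normal crossings in $\bP^1\times\bP^1$. If $N_1(r)$ counts the points where $h$ equals some $a_j$, then
$$(q-2)T(r,h)+\sum_j T(r,a_j)\leqq N_1(r)+o\bigl(T(r,h)+T(r,e^\phi)\bigr).$$
\end{enumerate}
\end{corollary}

Together with [Y15], part (i) settles (\ref{smt}) for all irregular projective surfaces, since a surface mapping onto a curve of genus $\geqq2$ carries no non-degenerate curve. In (iii) the moving targets need not be small with respect to $h$.

\begin{corollary}
\label{cor2}
Let $D=\sum_{i=1}^lD_i$ have simple normal crossings on a smooth projective surface $X$.
\begin{enumerate}
\item Let $1\leqq m_i\leqq\infty$ be such that $K_X+\sum(1-1/m_i)D_i$ is big. A curve $f$ that meets each $D_i$ only with multiplicities $\geqq m_i$, and satisfies {\rm(i)} or {\rm(ii)} of Theorem \ref{main}, is degenerate.
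\item If $K_X+D$ is big and a non-degenerate curve omits $D$, then $\bar q(X\setminus D)=0$. That is, {\rm(\ref{nw})} holds without the term $\dim X$.
\end{enumerate}
\end{corollary}

We do not obtain (\ref{smt}) for curves satisfying neither hypothesis of Theorem \ref{main}, and we prove nothing in higher dimension or for integral points.

The proof runs as follows. In \S2 we bound the failure of (\ref{smt}) by a measure on $\C$ that is dominated by the area of the projection to the base. This is a local form of the theorem on moving targets of Yamanoi and McQuillan (cf.\ [Y04], [Ga09]). If the projection is not small, then near a typical point $f$ looks like a section of the fibration over the whole plane, and one obtains a translation invariant probability measure on such sections. In \S3 we show that only its atoms can contribute to the failure. These atoms are algebraic curves, and in \S4 we add them to $D$. Passing to a limit seen from a random point is a familiar device (cf.\ [BS01]), and the use of rescaled subharmonic functions goes back to Eremenko and Sodin [ES91]. The result of \S3 is reminiscent of Szeg\H o's periodicity theorem for sequences with a spectral gap (cf.\ [BSW18]), which we do not use.

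\section{A curvature inequality.}

From now on $B$ is an elliptic curve or $\C^*$, and $\bar B$ is its smooth completion. Let $\pi:X\to\bar B$ be a surjective morphism from a smooth projective surface. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, identify $(1,1)$-forms with hermitian forms, and write $[S]$ for the counting measure of a discrete set $S$.

We call $(X,D)$ {\it prepared} if there is a finite set $\Delta\subset\bar B$, containing $\bar B\setminus B$ and some point of $B$, with the following properties. The divisor $D=D_h+\pi^{-1}(\Delta)_{\rm red}$ has simple normal crossings, $D_h$ has no vertical component, and over $B^0=\bar B\setminus\Delta$ the map $\pi$ is smooth and $D_h$ is \'etale. Around each point there are then coordinates $(x,y)$, and a coordinate $t$ on $\bar B$, of one of three kinds:
\begin{itemize}
\item[(a)] the point lies over $B^0$, $t=y$, and $D$ is empty or $\{x=0\}$;
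\item[(b)] $t=y^m$, and $D$ is $\{y=0\}$ or $\{xy=0\}$;
\item[(c)] $t=x^ly^m$, and $D=\{xy=0\}$.
\end{itemize}
Hence $d\pi:T_X(-\log D)\to\pi^*T_{\bar B}(-\log\Delta)$ is surjective. Its kernel $T_\pi$ is a line bundle with dual $K_X+D-\pi^*(K_{\bar B}+\Delta)$. It is trivial along $D_h$, where $x\partial_x$ generates it. Fix a hermitian metric on $T_\pi$, and let $\beta$ be the Chern form of its dual.

For $0\leqq E\leqq D$ put $\lambda_E=-\log\|\sigma_E\|^2$, where $\sigma_E$ is the canonical section and the metrics on the components are chosen so that each has $\lambda\geqq1$. Let $\theta$ denote the Poincar\'e form of $B^0$, and also its pull-back to $X$. We normalize it so that $dd^c$ of the logarithm of its density equals $\theta$. Then
\begin{equation}
\label{area}
\int_{B^0}\theta=\#(\Delta\cap B).
\end{equation}
The current $\beta+\theta$ represents $K_X+D$, and differs from a smooth form by $dd^c$ of a function which is $O(1+\log\lambda_D)$. Fix $C_1>0$ such that $\beta\geqq-C_1\theta$ on the curve $D_h$.

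\begin{lemma}
\label{metric}
Let $(X,D)$ be prepared, $\omega$ a K\"ahler form, and $\epsilon>0$. There are a continuous squared Finsler metric $\kappa\geqq\theta$ on $X\setminus D$, a constant $C$, and a neighborhood $\mathcal N$ of $D_h$ with the following properties. For a holomorphic map $s$ from a plane domain to $X$, with image neither in $D$ nor in a fibre, put
$$v_s=\log\kappa(ds/dz),\qquad
\fe(s)=s^*(\beta+\theta-\epsilon\omega)-[s^{-1}D]-dd^cv_s.$$
Then
\begin{enumerate}
\item $C^{-1}\lambda_D^{-2}|\cdot|^2\leqq\kappa\leqq C|\cdot|^2$ for a smooth metric $|\cdot|$ on $T_X(-\log D)$;
\item $\fe(s)\leqq Cs^*\theta$;
\item $\fe(s)\leqq\max(s^*\beta,-C_1s^*\theta)$ on $s^{-1}(\mathcal N)$.
\end{enumerate}
\end{lemma}

{\it Proof.}
Cover $X$ by the interiors of finitely many closed bidiscs $V_\alpha$ of the kinds (a), (b), (c). Choose them so that each meets only the components of $D$ through its centre, and each point of kind (c) lies in only one of them.

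On $V_\alpha$ let $\pr$ be the projection of $T_X(-\log D)$ onto $T_\pi$ whose kernel is that of $dx$, or of $dx/x$ if $\{x=0\}\subset D$. In case (a) put $\lambda=\lambda_D$. In cases (b) and (c) put $\lambda=\lambda_{D-\Gamma}$, where $\Gamma$ is the component containing $\{y=0\}$. For a parameter $\ell\geqq1$ we call $\|\pr\|^2/(\ell+\lambda)^2$ a {\it piece}, attached to $\Gamma$ in the last two cases. In case (c) there is a second piece, with $x$ and $y$ interchanged. Let $\kappa_\alpha$ be the maximum of the pieces on $V_\alpha$. We claim that, with $C$ independent of $\ell$,
\begin{equation}
\label{overlap}
\kappa_\alpha^{1/2}\leqq(1+C/\ell)\kappa_{\alpha'}^{1/2}+C\theta^{1/2}
\quad\hbox{on }V_\alpha\cap V_{\alpha'}.
\end{equation}
This can be checked locally. Near a point over $B^0$, two projections differ by a bounded multiple of $dt$ and the functions $\lambda$ by a bounded amount, so the claim is clear. A point of $V_\alpha\cap V_{\alpha'}$ over $\Delta$ ($\alpha\neq\alpha'$) lies on just one vertical component $\Gamma=\{y=0\}$. There two projections differ by $c\,dt/t$, with $c$ a holomorphic section of $T_\pi$. The two pieces attached to $\Gamma$ have the same $\lambda$, and along $\Gamma$ both projections annihilate the canonical section $y\partial_y$. So $c=O(|y|)$ and $c\,dt/t=O(\theta^{1/2})$. For a second piece on $V_\alpha$ we have only $c=O(1)$. But its $\lambda$ is comparable to $|\log|t||$, while $\lambda_{D-\Gamma}$ is bounded near the point. This proves (\ref{overlap}).

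Choose smooth functions $0\leqq\chi_\alpha\leqq1$ supported in the interior of $V_\alpha$, with $\max_\alpha\chi_\alpha=1$. Put
$$\kappa=\max\bigl(M\theta,\ \max_\alpha e^{\delta\chi_\alpha}\kappa_\alpha\bigr).$$
Given $\delta>0$, take $\ell$ and $M$ large. By (\ref{overlap}) the term with index $\alpha$ is then not maximal near $\partial V_\alpha$. So $\kappa$ is locally the maximum of a fixed finite set of terms. Property (i) and the inequality $\omega\leqq C\kappa$ are read off from the local forms.

Let $k$ be a piece multiplied by $e^{\delta\chi_\alpha}$. Since $\pr(ds/dz)$ is a holomorphic section of $s^*T_\pi$, we have off $s^{-1}D$
$$dd^c\log k(ds/dz)\geqq s^*\Bigl(\beta+\delta\,dd^c\chi_\alpha-\frac{2\,dd^c\lambda}{\ell+\lambda}+\frac{2\,d\lambda\wedge d^c\lambda}{(\ell+\lambda)^2}\Bigr).$$
If $\delta$ is small and $\ell$ is large, this is at least $s^*(\beta-\epsilon\omega/2)$. If $V_\alpha$ meets $D_h$, then $\partial\lambda+dx/x$ is smooth, so the bound improves to $s^*(\beta-\epsilon\omega)+c\,s^*k$ with $c>0$ independent of $M$. Let $\mathcal N$ be the complement of the bidiscs not meeting $D_h$.

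The Laplacian of a maximum is at least the smallest of the lower bounds for the terms attaining it. Where some $k$ is maximal we therefore get $\fe(s)\leqq s^*\theta$, and $\fe(s)\leqq(1-cM)s^*\theta$ over $\mathcal N$. Where $M\theta$ is maximal we get $\fe(s)\leqq s^*\beta$, and there $s^*\omega\leqq CMs^*\theta$. This gives (ii) and (iii) off $s^{-1}D$, once $cM\geqq C_1+1$. At a point $z_0\in s^{-1}D$ the function $v_s+\log|z-z_0|^2$ is bounded above by (i), so the inequalities extend across $z_0$.
{\it Q.E.D.}

\section{Stationary sections.}

Let $p:\C\to B$ be the universal covering and $\Lambda$ its group of periods, of rank $\nu$. Thus $\nu=2$, or else $\nu=1$ and $p=\exp$. Put $\Sigma=p^{-1}(\Delta)$ and $\bD_r=\{|\tau|<r\}$. Let $\fm$ be Lebesgue measure on the real span $\LR$ of $\Lambda$, normalized so that $\Lambda$ has covolume one.

A {\it section} over an open subset of $\C$ is a holomorphic map $s$ to $X$ with $\pi\circ s=p$. Let $s$ be a section not contained in $D$. By Lemma \ref{metric}, (i), $v_s$ is continuous off $s^{-1}D$, and equals $-\log|\tau-\tau_0|^2+O(\log|\log|\tau-\tau_0||)$ near $\tau_0\in s^{-1}D$. Hence
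\begin{equation}
\label{noatom}
\fe(s)\hbox{ has no point masses.}
\end{equation}

We give the space $\mathcal S$ of sections over $\C$ the topology of local convergence in measure, which is metrizable and separable. Let $\mu$ be a $\Lambda$-invariant Borel probability measure on $\mathcal S$. A measure $m(s)\geqq0$ on $\C$ is {\it covariant} if it depends measurably on $s$ and commutes with $\Lambda$. Let $P$ be a fundamental parallelogram or horizontal strip for $\Lambda$. The {\it density} $\langle m\rangle(s)$ is the conditional expectation of $m(s)(P)$ with respect to the invariant sets. We use the same notation for differences of such measures. By the ergodic theorem, for almost every $s$ with finite density,
\begin{equation}
\label{erg}
r^{-\nu}(\tau\mapsto\tau/r)_*\,m(s)\longrightarrow\langle m\rangle(s)\,\fm
\quad\hbox{weakly as }r\to\infty.
\end{equation}
For almost every $s$ with infinite density, $r^{-\nu}m(s)(\bD_r)\to\infty$.

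We need two facts from potential theory.

\begin{lemma}
\label{compact}
Let $u_k\leqq0$ satisfy $dd^cu_k\geqq-m_k$ on $\C$, where the measures $m_k\geqq0$ are locally uniformly bounded. Then a subsequence either tends to $-\infty$ locally in measure, or converges in $L^1_{\rm loc}$. In both cases this holds for area and for $\fm$. In the second case the measures $dd^cu_k$ converge weakly, with locally bounded total variation.
\end{lemma}

{\it Proof.}
On a disc, add to $u_k$ the logarithmic potential of $m_k$. The sums are subharmonic and uniformly bounded above, so the usual compactness theorem ([H\"o94], Theorem 3.2.12) applies. The map $\zeta\mapsto\log|\cdot-\zeta|$ is continuous into $L^1_{\rm loc}(\fm)$. Hence the potentials of weakly convergent measures converge in that space, and the Riesz decomposition gives the assertions about $\fm$.
{\it Q.E.D.}

\begin{lemma}
\label{hopf}
Let $V\geqq0$ be locally integrable with $dd^cV\leqq C\fm$. Take $V$ equal at each point to the limit of its means, so that it is lower semicontinuous. Suppose that, for some $e>0$, we have $dd^cV\leqq-e\fm$ near every point of $\LR$ where $V>0$. Then $V=0$ on $\LR$.
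\end{lemma}

{\it Proof.}
Suppose $V(\zeta_0)>0$ with $\zeta_0\in\LR$. If $V$ had no zero on $\LR$, it would be a non-constant positive superharmonic function on $\C$, which is impossible. So let $\zeta_1\in\LR$ be a zero nearest to $\zeta_0$. On the disc with centre $\zeta_0$ and radius $|\zeta_1-\zeta_0|$ we have $dd^cV\leqq-e\fm$, so $V$ dominates a positive multiple of the Green potential of $\fm$ in that disc.

If $\nu=2$, this potential vanishes to first order on the boundary. Hence the mean of $V$ on $|\zeta-\zeta_1|=\varrho$ is at least $c\varrho$ for small $\varrho$. If $\nu=1$, then $\fm$ lives on a diameter ending at $\zeta_1$. Between a point of this diameter at distance $u>2\varrho$ from $\zeta_1$, with $u$ less than the radius, and a point of the middle part of the small arc, the Green function is at least $c\varrho/u$. So the mean is at least $c\varrho\log(1/\varrho)$.

On the other hand $V(\zeta_1)=0$ and $dd^cV\leqq C\fm$, so Jensen's formula bounds the mean by $O(\varrho^\nu)$. In both cases this is a contradiction.
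{\it Q.E.D.}

The next statement is the heart of the paper.

\begin{proposition}
\label{rigid}
Let $(X,D)$ be prepared. If $\nu=1$, assume that $D_h$ is unramified over $0$ and $\infty$. Let $\mu$ be an invariant probability measure on $\mathcal S$ with $\int s^*\omega(P)\,d\mu<\infty$. Then almost every $s$ that is not an atom of $\mu$ satisfies
$$\langle s^*\beta\rangle\leqq\langle[s^{-1}D\setminus\Sigma]\rangle<\infty
\qquad\hbox{and}\qquad\langle\fe(s)\rangle\leqq0.$$
\end{proposition}

{\it Proof.}
Only finitely many sections lie in $D$, and we disregard them. Embed $X$ in a projective space. Let $\omega$ be the Fubini-Study form and $d\leqq1$ the chordal distance. For distinct sections $s_1,s_2$,
\begin{equation}
\label{chord}
dd^c\log d(s_1,s_2)^2\geqq-s_1^*\omega-s_2^*\omega.
\end{equation}
Let $\varsigma$ be the norm of the homomorphism $T_\pi\to T_X$, scaled so that $\varsigma\leqq1$. It is Lipschitz, and it is comparable to the distance to the union of $D_h$ and the points of kind (c). Let $\Psi$ consist of $-\lambda_D$, of $\log\varsigma^2$, and, if $\nu=1$, of the functions $\log d(\cdot,q)^2$ for the zeros $q$ of $\varsigma$ over $0$ and $\infty$. Each $\psi\in\Psi$ satisfies $\psi\leqq0$ and $dd^c\psi\geqq-C\omega$. By Jensen's formula the positive measure $dd^c\psi(s)+Cs^*\omega$ has mass $O(r^\nu)$ on $\bD_r$. So
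$$n(s)=s^*\omega+\sum_{\psi\in\Psi}|dd^c\psi(s)|\geqq[s^{-1}D]$$
has finite density almost everywhere. Suppose that
$$e(s)=\langle s^*\beta-[s^{-1}D\setminus\Sigma]\rangle>0$$
on a set of non-atoms of positive measure.

{\it Step 1. A uniform set of sections.}
Say that $s$ is $(R,M)$-{\it regular} at $\gamma\in\Lambda$ if the following hold on $\gamma+\bD_R$: the norm of $ds/d\tau$ and the mass of $n(s)$ are at most $M$, and the points of $s^{-1}D$ are $1/M$-separated. We also require $\lambda_D(s)\leqq M$ at some point of $\gamma+\bD_1$. For integers $R,M\geqq2$ consider the covariant measures:
\begin{itemize}
\item the part of $n(s)$ at distance more than $M$ from $\LR$;
\item the part of $\fm$ on $\{\psi(s)<-M\}$, for $\psi\in\Psi$;
\item the masses $1+n(s)(\gamma+\bD_R)$ placed at the $\gamma$ where $s$ is not $(R,M)$-regular.
\end{itemize}
Their densities tend to $0$ as $M\to\infty$, with $R$ fixed. By Egorov's theorem there is a set $\mathcal G$ of non-atoms, of positive measure, on which this convergence is uniform, $\langle n\rangle$ is bounded and $e>0$. We may also assume that (\ref{erg}) holds uniformly on $\mathcal G$ for these measures and for $n$, $s^*\omega$, $s^*\beta$ and $[s^{-1}D\setminus\Sigma]$. In particular, the discs $\gamma+\bD_R$ around any set of lattice points of small density carry a small part of $n(s)$, uniformly for $s\in\mathcal G$.

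Let $s_k\in\mathcal G$, $r_k\to\infty$ and $\psi\in\Psi$. The functions $-r_k^{-\nu}\psi(s_k(r_k\tau))$ tend to $0$ in $\fm$-measure. By Lemma \ref{compact} a subsequence converges to a function $\geqq0$ which vanishes on $\LR$ and has Laplacian bounded by a multiple of $\fm$. Hence
\begin{equation}
\label{ends}
\begin{array}{l}
\hbox{the limit is $0$ if $\nu=2$, and is a multiple of $|\re\tau|$}\\
\hbox{on each of the half-planes $\pm\re\tau>0$ if $\nu=1$.}
\end{array}
\end{equation}

{\it Step 2. Two nearby sections.}
The set $\mathcal G$ is uncountable, so it contains a section $s$ and a sequence $s_k\to s$ with $s_k\neq s$. Put $w_k=\log d(s,s_k)^2$ and
$$F_k(r)=-r^{-2\nu}\int_{\bD_r}w_k\,d\fm.$$
By (\ref{chord}) and Lemma \ref{compact}, $F_k(r)\to\infty$ for each fixed $r$. For fixed $k$ and large $r$, Jensen's formula bounds the mean of $-w_k$ on $|\tau|=r$ by $Cr^\nu$, with $C$ independent of $k$. By Lemma \ref{compact} again, $\limsup_{r\to\infty}F_k(r)\leqq C_0$ with $C_0$ independent of $k$. So there are $r_k\to\infty$ with $F_k(r_k)=C_0+1$.

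Put $u=\log\varsigma^2(s)$. After passing to a subsequence we have limits
$$W=-\lim r_k^{-\nu}w_k(r_k\tau)\geqq0,\qquad U=-\lim r_k^{-\nu}u(r_k\tau),$$
with $dd^cW\leqq C\fm$ and $\int_{\bD_1}W\,d\fm>0$. By (\ref{ends}), $U=0$ on $\LR$ and $dd^cU\geqq0$. We shall show that $V=W-U$ satisfies the hypotheses of Lemma \ref{hopf}, which gives a contradiction.

{\it Step 3. On $\{W>0\}$ we have $dd^cV\leqq-e(s)\fm$.}
Let $\chi\geqq0$ be smooth with compact support in $\bD_R$, and fix $M$ and $\eta>0$. We first show that there is $M'$ with the following property. If $s_1\neq s_2$ are $(R,M)$-regular at $0$, and $d(s_1,s_2)\leqq1/M'$ on half of $\bD_1$ with respect to $\fm$, then
\begin{equation}
\label{local}
\int\chi\,dd^c\log\frac{d(s_1,s_2)^2}{\varsigma(s_1)^2}\geqq\int\chi\bigl(s_1^*\beta-[s_1^{-1}D\setminus\Sigma]\bigr)-\eta.
\end{equation}
By compactness it is enough to consider a sequence of pairs converging locally uniformly on $\bD_R$ to one and the same section $s_\infty\not\subset D$. The assertion is then local.

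Along a section $\pi$ is a submersion, so we have coordinates $(x,\tau)$. Let $x_i$ be the coordinate of $s_i$. If $D_h$ is absent, the logarithm in (\ref{local}) is, up to a constant and a uniformly small function,
$$\log|x_1-x_2|^2+\log\|\partial_x\|^2.$$
If $D_h=\{x=0\}$, it is
$$\log|(x_1-x_2)/x_1|^2+\log\|x\partial_x\|^2.$$
The norms are those of $T_\pi$ along $s_1$, so the last terms contribute $s_1^*\beta$.

It remains to examine, in the second case, a zero $\tau_0$ of $x_\infty$, say of order $j$. By separation, each $x_i$ has a single zero near $\tau_0$, of order $j$. If $\tau_0\in\Sigma$, both zeros are at $\tau_0$, because $\Sigma\subset s_i^{-1}D$. Then $(x_1-x_2)/x_1$ is holomorphic. Otherwise write $x_i=\xi_i^j$, where $\xi_1$ and $\xi_2$ converge to the same function with a simple zero. For each $j$-th root of unity $\zeta\neq1$, the factor $\xi_1-\zeta\xi_2$ of $x_1-x_2$ has a zero tending to $\tau_0$. So the divisor of $(x_1-x_2)/x_1$ contributes at least $-1$ at $\tau_0$ in the limit. This proves (\ref{local}).

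Now let $\varphi\geqq0$ be a test function supported in $\{W>0\}$. Choose $\chi$ so that $\sum_\gamma\chi(\cdot-\gamma)\leqq1$, with equality except on a set where $n$ has density less than $\eta$, uniformly on $\mathcal G$. The rescaled $w_k$ converge in $L^1_{\rm loc}(\fm)$, and $W$ is bounded away from $0$ on the support of $\varphi$. So, if $M$ is large, (\ref{local}) applies to $s$ and $s_k$ at all $\gamma\in r_k\,\mathrm{supp}\,\varphi$ outside a set of arbitrarily small density.

Multiply these inequalities by $\varphi(\gamma/r_k)$ and add. On what remains, use
$$dd^c(w_k-u)\geqq-n(s)-n(s_k)$$
and Step 1. Replacing $\varphi(\gamma/r_k)$ by $\varphi(\tau/r_k)$ costs $o(r_k^\nu)$, because the total variations are $O(r_k^\nu)$. We obtain
$$-\int\varphi\,dd^cV\geqq e(s)\int\varphi\,d\fm-O(\eta),$$
and $\eta$ is arbitrary.

{\it Step 4. We have $V\geqq0$.}
This is clear where $U=0$. So let $\nu=1$, and consider one of the two half-planes, on which $U=a|\re\tau|$ with $a>0$. Apply (\ref{ends}) to every $\psi\in\Psi$, both along $s$ and along $s_k$. The function $W$ is lower semicontinuous and positive at some point of $\LR$. Hence it exceeds all these limits on an open subset of the half-plane. Since $\varsigma$ and $d(\cdot,q)$ are Lipschitz, their limits along $s$ and along $s_k$ agree there, and so on the whole half-plane.

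Both $\varsigma(s)$ and the base coordinate are exponentially small. So for some zero $q$ of $\varsigma$ in the boundary fibre, the limit belonging to $\log d(\cdot,q)^2$ is not zero. Thus, off a set whose rescaled area tends to $0$, both $s$ and $s_k$ lie close to $q$. Either $q$ is of kind (c), or it is of kind (b) with $m=1$, by our assumption on $D_h$. In both cases two points of one fibre near $q$ satisfy $d(s,s_k)\leqq C(\varsigma(s)+\varsigma(s_k))$. Hence $W\geqq U$.

This proves the first assertion. For the second, (\ref{area}) gives
$$\langle\fe(s)\rangle\leqq e(s)-\langle dd^cv_s\rangle.$$
Here the negative part of $dd^cv_s$ has finite density, by Lemma \ref{metric}, (ii). Since $\kappa\geqq\theta$, we have $v_s\geqq-C\log(2+|\tau|)$. Jensen's formula and (\ref{erg}) then force $\langle dd^cv_s\rangle\geqq0$.
{\it Q.E.D.}

\section{Proofs}

For a measure $m$ on $\C$ put $T(r,m)=\int_1^rm(\bD_t)\,dt/t$. We use the first main theorem and the lemma on the logarithmic derivative freely; see [NW14].

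{\it (a) Reductions.}

Let $\rho:X'\to X$ be a generically finite surjective morphism of smooth surfaces, and let $D'\supset\rho^{-1}D$ have simple normal crossings. By the logarithmic ramification formula,
$$G=K_{X'}+D'-\rho^*(K_X+D)$$
is effective, and it contains every component of $D'$ not lying over $D$. So a curve $s$ and a lift $s'\not\subset D'\cup G$ satisfy
\begin{equation}
\label{ram}
[s'^{-1}D']\leqq[s^{-1}D]+s'^*G.
\end{equation}
By the first main theorem, (\ref{smt}) for a blow-up $(X',D')$ implies it for $(X,D)$. We may therefore assume that there is a morphism $\pi:X\to\bar B$ for which $(X,D)$ is prepared and $g=\pi\circ f$ takes values in $B$. Write $g=p\circ\phi$, with $\phi$ entire and non-constant.

Let $\omega$ be a Fubini-Study form on $X$, and put $T(r)=T(r,f^*\omega)$. Then $T(r)\geqq cr$ for large $r$. By Borel's lemma the set $E$ where $T(r+1/T(r))>2T(r)$ has finite measure. For $r\notin E$, the logarithmic derivative of {\it every} non-constant rational function of $f$ has proximity function $O(\log T(r))$, and the same holds for the lifts of $f$ used below. Put
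$$\fd(s)=s^*(\beta+\theta)-[s^{-1}D].$$
Then $T(r,\fd(f))=T_f(r,K_X+D)-N_1(r,f^*D)+O(\log T(r))$.

Suppose the theorem fails. Then there are $\epsilon_0>0$ and $r_k\to\infty$, $r_k\notin E$, with
\begin{equation}
\label{fail}
T(r_k,\fd(f))\geqq\epsilon_0T(r_k).
\end{equation}
Let $\omega_B$ be a smooth positive form of area one on $\bar B$, and put $T_k=T(r_k,g^*\omega_B)=O(T(r_k))$. By Lemma \ref{metric}, (i), the mean of $v_f$ on $|z|=r_k$ is at most $O(\log T(r_k))$. Lemma \ref{metric}, (ii), with $\epsilon=\epsilon_0/2$, and Jensen's formula now show that $T(r_k)=O(T_k)$.

{\it (b) The limit measure.}

For an integer $N$, let $g_N:\C\to\C/N\Lambda$ be induced by $\phi$. Let $Q_N\subset\C$ be $N-1$ times the centred fundamental parallelogram if $\nu=2$, and the square $|\re\tau|,|\mathrm{Im}\,\tau|<\pi(N-1)$ if $\nu=1$. Its closure embeds in $\C/N\Lambda$. Let $S(t)$ and $L(t)$ be the mean covering number and the boundary length of $g_N|\bD_t$, taken in the completion of $\C/N\Lambda$.

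We recall Ahlfors' theorems [A35]. Over $q$ Jordan domains with disjoint closures, in a compact surface of Euler characteristic $\chi$, there are at least $(q-\chi)S-O(L)$ islands. Over each domain the degrees of the islands add up to at most $S+O(L)$. We apply this to $Q_N$ if $\nu=2$. If $\nu=1$ we add two small discs around $0$ and $\infty$, over which there are no islands. It follows that $\bD_t$ contains at least $S(t)-C_NL(t)$ islands of degree one over $Q_N$.

We have $\int_1^{r_k}S\,dt/t=N^{-\nu}T_k+O(1)$. Since $L^2\leqq C_NtS'$, Schwarz's inequality gives
$$\int_1^{r_k}L\,\frac{dt}t\leqq C_N\bigl(\log(2+S(r_k))\bigr)^{1/2}(T_k+\log r_k)^{1/2}=o(T_k),$$
because $S(r_k)=O(r_kT(r_k)^2)$ for $r_k\notin E$. Give an island $I$ of degree one the weight $c_I=\int dt/t$, taken over those $t\in[1,r_k]$ with $I\subset\bD_t$. If $N=N_k$ tends to infinity slowly enough, then
$$\sum_Ic_I\geqq(1-o(1))N_k^{-\nu}T_k.$$

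On each such island, composing $f$ with the inverse of $g_N$ gives a section $s_I$ over $Q_N$. Choose $I$ at random with probability proportional to $c_I$. Choose $\gamma$ uniformly among the $(1-o(1))N^\nu$ lattice points of $Q_N$ at distance at least $\sqrt N$ from its boundary. Put $s^{(k)}=s_I(\cdot+\gamma)$.

Let $m(s)\geqq0$ be a measure attached to holomorphic maps $s$ and compatible with restriction and reparametrization. Let $\chi\geqq0$ be continuous with compact support and $\sum_\gamma\chi(\cdot-\gamma)\leqq1$. The islands are disjoint, so
\begin{equation}
\label{sample}
T(r_k,m(f))\geqq\sum_Ic_I\,m(f)(I)\geqq(1-o(1))\,T_k\ \mathbf E\!\int\chi\,dm(s^{(k)}).
\end{equation}
Taking $m(s)=s^*\omega$, we see that the expected area of $s^{(k)}$ on each fixed disc is bounded.

A sequence of holomorphic maps with locally bounded areas has a subsequence that converges, locally uniformly off a discrete set, to a holomorphic map. So the laws of the $s^{(k)}$, taken jointly with their areas on the discs $\bD_R$ ($R=1,2,\ldots$), are tight. Pass to a subsequence and use Skorokhod's representation. We may then assume that, almost surely, $s^{(k)}$ converges in measure, with locally bounded areas, to a section $s\in\mathcal S$. The law $\mu$ of $s$ is $\Lambda$-invariant, by the choice of $\gamma$. By (\ref{sample}) and Fatou's lemma, $h(s)=\langle s^*\omega\rangle$ is integrable.

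An atom of $\mu$ has a finite orbit and finite area per period. It therefore parametrizes an algebraic curve, which is \'etale over $B$. Fix $\eta>0$. Since $\sum\mu(\{s\})h(s)<\infty$, there are $H\geqq1$ and a finite $\Lambda$-invariant set $Y$ of atoms with $h\leqq H$ such that
\begin{equation}
\label{tail}
\sum_{s\notin Y}\mu(\{s\})(h(s)+H)<\eta.
\end{equation}
Indeed, first choose $H$ so that the atoms with $h>H$ contribute less than $\eta/2$, and then choose $Y$.

{\it (c) Adding the atoms to the divisor.}

Choose $\Lambda'=n\Lambda$ fixing all sections in $Y$ and all sections contained in $D$. If $\nu=1$, we also take $n$ divisible by the ramification indices of $D_h$ over $0$ and $\infty$. Let $B'=\C/\Lambda'$. Let $X_1$ be the normalization of $X\times_{\bar B}\bar B'$, with its toric singularities over $0$ and $\infty$ resolved torically. On $X_1$, the canonical divisor plus the reduced preimage of $D$ is the pull-back of $K_X+D$.

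Over $0$ and $\infty$, the members of $Y$ and the branches of the preimage of $D_h$ are now local sections $x=b_i(t)$. Blow up successively the points where two of them meet. Over $B'$, blow up as needed and add fibres. We obtain $\rho:X'\to X$ and a prepared pair $(X',D')$ over $\bar B'$, where $D'_h$ comes from $D_h$ and $Y$ and is unramified over $0$ and $\infty$. Let $G$ be as in (a). We note:
\begin{equation}
\label{Gbound}
\begin{array}{l}
\hbox{near a point of $X'$ over $0$ or $\infty$, either $G=0$,}\\
\hbox{or $G\leqq\mathrm{div}(x-b_i(t))$ for some $i$.}
\end{array}
\end{equation}
In fact the $j$-th exceptional curve along the section $b_i$ has multiplicity $j$ in $\mathrm{div}(x-b_i)$ and at most $j$ in $G$. The section itself has multiplicity at most $1$ in $G$. Moreover the components of $G$ through a given point all belong to the chain of one section.

Let $\beta',\theta',\omega'$ be the forms of \S2 on $X'$. Apply Lemma \ref{metric} to $(X',D')$, with $\epsilon$ so small that $\epsilon T(r_k,f'^*\omega')\leqq\eta T_k$ for every lift $f'$ of $f$. Denote the resulting objects by $v'$ and $\fe'$. There is a function
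$$\psi=\log\|\sigma_G\|^2+O(1+\log\lambda_{D'})
\quad\hbox{with}\quad dd^c\psi=G+\rho^*(\beta+\theta)-(\beta'+\theta').$$
A map $s$ from a simply connected domain to $\pi^{-1}(B)$ has $[\Lambda:\Lambda']$ lifts $s'$ to $X'$. A subscript $s$ will denote the average over these lifts. Thus $\omega'_s$, $\theta'_s$, $\beta'_s$ are the averaged pull-backs, $\fe'_s$ is the average of $\fe'(s')$, and $\Phi_s$ is the average of $v'_{s'}+\psi\circ s'$. Put
$$\ff(s)=\fd(s)-\epsilon\omega'_s-dd^c\Phi_s.$$
By (\ref{ram}) and Lemma \ref{metric},
\begin{equation}
\label{fbound}
\ff(s)\leqq\fe'_s\leqq C\theta'_s.
\end{equation}
The mean of $\Phi_f$ on $|z|=r_k$ is at most $O(\log T_k)$. So Jensen's formula gives
\begin{equation}
\label{jensen}
T(r_k,\fd(f))\leqq T(r_k,\ff(f))+(\eta+o(1))T_k.
\end{equation}

{\it (d) Proof of Theorem \ref{main}.}

Consider a sample $s^{(k)}\to s$, and a subsequence converging locally uniformly off a discrete set $\Theta$. We enlarge $\Theta$ to contain the points over which the lifts of $s$ meet vertical components of $D'$. If the lifts do not lie in $D'$, we include all points where they meet $D'$. By (\ref{fbound}), any weak limit of the measures $\ff(s^{(k)})$ gives non-positive mass (possibly $-\infty$) to the points of $\Theta$. We bound such a limit by a covariant measure $\ff_\infty(s)$ in three cases.

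{\it Case 1: the lifts of $s$ lie in $D'$.}
By Lemma \ref{metric}, (iii), the limit is at most $\beta'_s$ off $\Theta$, hence everywhere. Take $\ff_\infty(s)=\beta'_s$. Its density is $0$, because $T_\pi$ is trivial along $D'_h$.

{\it Case 2: the lifts do not lie in $D'$, and $s$ is not an atom.}
Off $\Theta$ the functions $v'$ converge locally uniformly. By (\ref{noatom}) and (\ref{fbound}) we may take $\ff_\infty(s)=\fe'_s$. The mean area of the lifts is finite, by (\ref{sample}) and Fatou's lemma. So Proposition \ref{rigid}, applied to $(X',D')$ and $\Lambda'$, shows that the density is $\leqq0$ almost surely.

{\it Case 3: $s$ is an atom whose lifts do not lie in $D'$.}
We claim that we may take
$$\ff_\infty(s)=s^*(\beta+\theta)-dd^c\Phi_s.$$
This is clear off $\Theta$. Let $v$ be given by Lemma \ref{metric} for the original pair $(X,D)$, with a constant $\epsilon_1$ such that $\epsilon_1\rho^*\omega\leqq\epsilon\omega'$. Then
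$$\ff(s^{(k)})\leqq C(s^{(k)})^*\theta+dd^c\bigl(v_{s^{(k)}}-\Phi_{s^{(k)}}\bigr).$$
Test this against a cut-off function equal to $1$ near a point $\tau_0\in\Theta$. Let $k\to\infty$, and then shrink the support. The limit has mass at most $dd^c(v_s-\Phi_s)(\{\tau_0\})$ at $\tau_0$. Since $dd^cv_s(\{\tau_0\})\leqq0$, the claim follows.

Let $\Lambda''\subset\Lambda'$ be a subgroup of finite index $j$ in $\Lambda$ that fixes $s$. Then $j\langle\ff_\infty\rangle$ is the integral of $\ff_\infty(s)$ over $\C/\Lambda''$. The term $s^*(\beta+\theta)$ contributes at most $C_0jh(s)$. Here and below $C_0$ denotes constants depending only on $(X,D)$, $\beta$ and $\omega$; note that $h$ is bounded away from $0$.

If $\nu=2$, the term $-dd^c\Phi_s$ contributes nothing. If $\nu=1$, it contributes the point masses of $dd^c\Phi_s$ at the two ends of $\C/\Lambda''$. These are the averaged intersection multiplicities of the lifts with $G$ there, since the other terms of $\Phi_s$ grow more slowly than a logarithm. By (\ref{Gbound}), each multiplicity is at most the order of contact with one local section $b_i$. If $b_i$ comes from $D_h$, this order is at most $\deg s^*D\leqq C_0jh(s)$. If it comes from $s_1\in Y$, it is at most the Lelong number of $\log d(s,s_1)^2$ at that end, which is at most $j(h(s)+h(s_1))$ by (\ref{chord}). Hence
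$$\langle\ff_\infty\rangle(s)\leqq C_0(h(s)+H).$$

The atoms in Case 3 do not belong to $Y$, so the three cases and (\ref{tail}) give $\int\langle\ff_\infty\rangle\,d\mu\leqq C_0\eta$. The form $\theta'_s$ is the pull-back of a form of finite area $a$ on $B$, and $T(r_k,\theta'_f)=(a+o(1))T_k$. Apply (\ref{sample}) to the positive measure $C\theta'_s-\ff(s)$. Use Fatou's lemma, and let $\sum_\gamma\chi(\cdot-\gamma)$ increase to $1$. We get
$$\liminf_k\frac{T(r_k,C\theta'_f-\ff(f))}{T_k}\geqq\int\bigl\langle(C\theta'_s-\ff_\infty(s))^+\bigr\rangle d\mu\geqq Ca-C_0\eta.$$
Thus $T(r_k,\ff(f))\leqq(C_0\eta+o(1))T_k$. By (\ref{jensen}),
$$T(r_k,\fd(f))\leqq\bigl((C_0+1)\eta+o(1)\bigr)T_k.$$
Since $C_0$ does not depend on $\eta$ and $T_k=O(T(r_k))$, this contradicts (\ref{fail}) for small $\eta$.
{\it Q.E.D.}

{\it (e) Proofs of Corollaries \ref{cor1} and \ref{cor2}.}

For Corollary \ref{cor1}, (i), use the Albanese map. For (ii), if the omitted curves are $P_i=0$ with $\deg P_i=d_i$, take $\varphi=P_1^{d_2}/P_2^{d_1}$. For (iii), take $f=(e^\phi,h)$ and the divisor in the statement. Then $T_f(r,K_X+D)$ equals the left side up to a bounded term.

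In Corollary \ref{cor2}, (i), we have $N_1(r,f^*D)\leqq\sum m_i^{-1}T_f(r,D_i)+O(1)$. If $f$ were non-degenerate, Theorem \ref{main} would make the order function of a big divisor $o(T_f(r))$, which is impossible.

For (ii), let $\bar q=\bar q(X\setminus D)$. If $\bar q=1$, the quasi-Albanese variety is $\C^*$ or an elliptic curve, and (i) applies with all $m_i=\infty$. If $\bar q\geqq2$ and the quasi-Albanese image is a curve, that curve is hyperbolic, so every entire curve lies in a fibre. If the image is a surface, we use the theorem of [CDY22]: on a variety of log general type with a generically finite map to a semi-abelian variety, all entire curves lie in a proper algebraic subset. Finally, $\bar q=q(X)+l-\mathrm{rank}_{\mathbf Z}\{c_1(D_i)\}_{i=1}^l$.
{\it Q.E.D.}

\begin{remark}{\rm
(i) The inequality is sharp. Let $f=(1:e^z:e^{\sqrt2z})$, and let $D$, of degree $d$, contain the three coordinate lines. The first main theorem gives $N_1(r,f^*D)\leqq(d-3)T_f(r,\mathcal O(1))+O(1)$, so Corollary \ref{cor1}, (ii) is an asymptotic equality.

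(ii) Non-degeneracy cannot be dropped. The curve $(1:e^z:-e^z)$ omits the three coordinate lines and the line $x_0+x_1+x_2=0$. It comes from a periodic section, which is the kind of exception that Proposition \ref{rigid} allows.}
\end{remark}

\section*{\centerline{\normalsize\it References}}

{\small
\begin{itemize}
\setlength{\itemsep}{-2pt}
\item[{[A35]}] L.V. Ahlfors, Zur Theorie der \"Uberlagerungsfl\"achen, Acta Math.\ {\bf 65} (1935), 157-194.
\item[{[BS01]}] I. Benjamini and O. Schramm, Recurrence of distributional limits of finite planar graphs, Electron.\ J. Probab.\ {\bf 6} (2001), no.\ 23.
\item[{[BSW18]}] A. Borichev, M. Sodin and B. Weiss, Spectra of stationary processes on $\mathbf Z$, in: 50 Years with Hardy Spaces, Birkh\"auser, 2018, 141-157.
\item[{[CDY22]}] B. Cadorel, Y. Deng and K. Yamanoi, Hyperbolicity and fundamental groups of complex quasi-projective varieties, arXiv:2212.12225.
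\item[{[DL07]}] G. Dethloff and S. Lu, Logarithmic surfaces and hyperbolicity, Ann.\ Inst.\ Fourier {\bf 57} (2007), 1575-1610.
\item[{[ES91]}] A. Eremenko and M. Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, Algebra i Analiz {\bf 3} (1991), 131-164.
\item[{[Ga09]}] C. Gasbarri, The strong $abc$ conjecture over function fields (after McQuillan and Yamanoi), Ast\'erisque {\bf 326} (2009), 219-256.
\item[{[G72]}] P. Griffiths, Holomorphic mappings: survey of some results and discussion of open problems, Bull.\ Amer.\ Math.\ Soc.\ {\bf 78} (1972), 374-382.
\item[{[H\"o94]}] L. H\"ormander, Notions of Convexity, Birkh\"auser, Boston, 1994.
\item[{[HWX26]}] L. Hou, P. Wang and S.-Y. Xie, Invariant two-jets and effective hyperbolicity for complements of two plane curves, arXiv:2608.22714.
\item[{[N81]}] J. Noguchi, Lemma on logarithmic derivatives and holomorphic curves in algebraic varieties, Nagoya Math.\ J. {\bf 83} (1981), 213-233.
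\item[{[NW02]}] J. Noguchi and J. Winkelmann, Holomorphic curves and integral points off divisors, Math.\ Z. {\bf 239} (2002), 593-610.
\item[{[NW14]}] J. Noguchi and J. Winkelmann, Nevanlinna Theory in Several Complex Variables and Diophantine Approximation, Springer, Tokyo, 2014.
\item[{[NWY07]}] J. Noguchi, J. Winkelmann and K. Yamanoi, Degeneracy of holomorphic curves into algebraic varieties, J. Math.\ Pures Appl.\ {\bf 88} (2007), 293-306.
\item[{[NWY08]}] J. Noguchi, J. Winkelmann and K. Yamanoi, The second main theorem for holomorphic curves into semi-abelian varieties II, Forum Math.\ {\bf 20} (2008), 469-503.
\item[{[V98]}] P. Vojta, A more general $abc$ conjecture, Internat.\ Math.\ Res.\ Notices (1998), 1103-1116.
\item[{[Y04]}] K. Yamanoi, The second main theorem for small functions and related problems, Acta Math.\ {\bf 192} (2004), 225-294.
\item[{[Y15]}] K. Yamanoi, Holomorphic curves in algebraic varieties of maximal Albanese dimension, Internat.\ J. Math.\ {\bf 26} (2015), 1541006.
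\end{itemize}
}
\end{document}
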